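\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[marginratio=1:1,height=584pt,width=430pt,tmargin=117pt]{geometry}
\usepackage[linktocpage=true]{hyperref}
\usepackage{enumitem}
\setlist[enumerate]{label=$\mathrm{(\alph*)}$,leftmargin=8mm}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\cO{\mathcal{O}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cT{\mathcal{T}}
\def\hO{\widehat{\mathcal{O}}}
\def\gr{\operatorname{gr}}
\def\DR{\operatorname{DR}}
\def\gDR#1{\gr_{#1}\!\DR}
\def\Kos{\mathrm{Kos}}
\def\Sp{\operatorname{Sp}}
\def\Sym{\operatorname{Sym}}
\def\RHom{\operatorname{RHom}}
\def\red{\mathrm{red}}
\def\vir{\mathrm{vir}}
\def\VW{\mathsf{VW}}
\def\vw{\mathsf{vw}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
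\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{corollary*}{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{thmAp}{Theorem A$'$}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Vanishing cycles and Vafa--Witten invariants]{Vanishing cycles, virtual structure sheaves\\ and Vafa--Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}

\begin{abstract}
We prove that cohomological Donaldson--Thomas theory determines $K$-theoretic Donaldson--Thomas theory. On any oriented quasi-projective d-critical scheme with a linearized torus action scaling the d-critical structure, the symmetrized virtual structure sheaf is a specialization of the graded de Rham complex of the Hodge module of vanishing cycles. For projective moduli spaces, the Nekrasov--Okounkov index is therefore the Hodge spectrum of the critical cohomology. For stable Higgs sheaves on an arbitrary smooth projective surface, the virtual and the cohomological refined Vafa--Witten invariants are two specializations of one rational function, which is read off from a complex of Hodge modules on the Hitchin base. We also express the Tanaka--Thomas invariant as an explicit weighted Euler characteristic.
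\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a smooth projective complex surface. Vafa and Witten \cite{VW} predicted that the generating series counting sheaves on $S$ are modular forms. In rank one, Nakajima \cite{Nak} realized this series as the character of a Heisenberg algebra acting on the cohomology of the Hilbert schemes of $S$. Mellit, Minets, Schiffmann and Vasserot \cite{MMSV} have since determined the whole algebra of punctual Hecke operators. It is a deformed $W_{1+\infty}$-algebra, whose two halves act on the Borel--Moore homology of stacks of sheaves of any rank. By dimensional reduction \cite{Kinjo}, this homology is the critical cohomology of the stack of Higgs sheaves on $S$.

\medskip

In higher rank, the link with the prediction of \cite{VW} breaks down on surfaces of general type. Tanaka and Thomas \cite{TT} attach two numbers to a moduli space $N$ of stable Higgs sheaves,
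\begin{equation}\label{E:twoVW}
\VW=\int_{[N^{\Gm}]^\vir}\frac{1}{e(N^\vir)},\qquad \vw=\chi(N,\nu_N).
\end{equation}
Here $\Gm$ scales the Higgs field, $N^\vir$ is the virtual normal bundle and $\nu_N$ is the Behrend function. The Euler characteristic of the critical cohomology is $\vw$. The two numbers agree if $\deg K_S<0$ or if $S$ is a K3 surface \cite{TT}, \cite{MT}. They differ in general, and it is $\VW$ which matches the formulas of physics. See \cite{JT} for the case of a shifted cotangent bundle and \cite{GKMT} for a recent survey.

\medskip

The purpose of this paper is to show that the cohomological theory nevertheless determines $\VW$, together with its $K$-theoretic refinement \cite{Thomas}, provided that it is taken relative to the Hitchin base. This follows from a general comparison between the two refinements of Donaldson--Thomas theory, which we first recall.

\subsection{Two refinements of Donaldson--Thomas theory}
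Let $(N,s)$ be an oriented d-critical scheme in the sense of Joyce \cite{Joyce}. Thus $N$ is locally the critical locus of a function $W$ on a smooth variety, and it carries a square root $K_{N,s}^{1/2}$ of its virtual canonical bundle. The main examples are moduli spaces of stable objects on Calabi--Yau threefolds. Assume that a torus $T$ acts on $N$ and scales $s$ by a character $\kappa$. Nekrasov and Okounkov \cite{NO} consider the symmetrized virtual structure sheaf and its equivariant index,
$$\hO_N=\cO_N^\vir\otimes K_{N,s}^{1/2},\qquad \chi_T(N,\hO_N).$$
Cohomological Donaldson--Thomas theory \cite{KS}, \cite{BBDJS} considers instead the mixed Hodge module $\Phi_N$ glued from the vanishing cycles of the functions $W$. Its definition does not involve $T$. The critical cohomology is $H^*(N,\Phi_N)$.

\subsection{The spectral de Rham complex}
The semisimple part of the monodromy splits the filtered $\cD$-module of $\Phi_N$ into eigenspaces $\Phi_{N,\beta}$, indexed by rational numbers $-1<\beta\leqslant 0$. For $a=q+\beta$ with $q\in\Z$, we set
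$$\DR_a\Phi_N=\gr^F_q\DR(\Phi_{N,\beta}),\qquad
\Sp_N(y)=\sum_{i,q,\beta}(-1)^i\dim\gr_q^FH^i(N,\Phi_{N,\beta})\,y^{q+\beta}.$$
We call $\Sp_N$ the Hodge spectrum of $N$. The complex $\DR_a\Phi_N$ has coherent cohomology, and it is acyclic for all but finitely many $a$. We show in \S\S\ref{sec:hodge}--\ref{sec:koszul} that a finite cover of $T$ acts canonically on it. For instance, if $N$ is smooth of dimension $n$ with its standard orientation, then $\DR_{n/2-i}\Phi_N=\Omega^i_N[n-i]$.

\subsection{Main results}
We refer to \S\ref{sec:notations} for the conventions. In particular, $N$ is quasi-projective and $G^T(N)$ is its equivariant Grothendieck group of coherent sheaves.

\begin{thmintro}[\S\ref{sec:proofA}]\label{thmA}
Let $(N,s)$ be an oriented d-critical $T$-scheme of weight $\kappa$. In $G^T(N)$ we have
$$\hO_N=\sum_{a\in\Q}\kappa^a\,[\DR_a\Phi_N].$$
\end{thmintro}

We do not assume that $N$ is proper or that it is a global critical locus, and there is no condition on the fixed points. The right hand side commutes with direct images.

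\begin{thmAp}[\S\ref{sec:proofB}]
Let $h:N\to B$ be an equivariant projective morphism to a smooth $T$-scheme. In $G^T(B)$ we have
$$h_*\hO_N=\sum_{i,a}(-1)^i\kappa^a\,[\DR_a\cH^i(h_*\Phi_N)].$$
For a given $\kappa$, this depends only on the class of $h_*\Phi_N$ in the non-equivariant Grothendieck group of mixed Hodge modules on $B$ with an automorphism of finite order.
\end{thmAp}

Hence any linear identity between such direct images yields the same identity between equivariant $K$-theoretic invariants. When $B$ is a point, the two refinements coincide.

\begin{corollary*}
If $N$ is projective, then $\chi_T(N,\hO_N)=\Sp_N(\kappa)$.
\end{corollary*}

If $\kappa\neq1$, the Hodge spectrum of a projective $N$ can thus be computed by virtual localization. We next describe how the two refinements differ when $N$ is not proper. Let $T=\Gm$, with standard character $t$, and assume that
\begin{equation}\label{E:contracting}
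\parbox{0.83\textwidth}{there is an equivariant projective morphism $h:N\to B=\A^d$, where the coordinates $x_1,\dots,x_d$ of $B$ have weights $t^{w_1},\dots,t^{w_d}$ with $w_i>0$.}
\end{equation}
We introduce the two-variable index
$$Z_N(y,t)=\sum_{a\in\Q}y^a\,\chi_T(N,\DR_a\Phi_N).$$

\begin{thmintro}[\S\ref{sec:proofB}]\label{thmB}
Assume that \eqref{E:contracting} holds.
\begin{enumerate}
\item The product $Z_N(y,t)\prod_i(1-t^{w_i})$ is a finite integral combination of monomials $y^at^b$ with $a\in\Q$ and $b\in\Q_{\geqslant0}$. It depends only on the class of $h_*\Phi_N$.
\item We have $Z_N(\kappa,t)=\chi_T(N,\hO_N)$.
\item We have $Z_N(y,0)=\Sp_N(y)$ and $Z_N(1,t)=\chi(N,\nu_N)$.
\end{enumerate}
\end{thmintro}

There is a numerical counterpart, which extends Behrend's theorem \cite{Behrend} to actions that do not preserve $s$. Let $w$ be a positive common multiple of the $w_i$. Let $g_1,\dots,g_d$ be a general basis of the span of the monomials $x_i^{w/w_i}$, and set
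$$N_j=h^{-1}\big(\{g_1=\dots=g_j=0,\ g_{j+1}=1\}\big),\qquad 0\leqslant j<d.$$

\begin{thmintro}[\S\ref{sec:proofC}]\label{thmC}
Assume that \eqref{E:contracting} holds and that $\kappa=t^k$ with $k\neq0$. The virtual count of $N$, defined by localization, is
$$\int_{[N]^\vir}1=\chi(N,\nu_N)-\frac kw\sum_{j=0}^{d-1}\Big(1-\frac kw\Big)^{j}\chi(N_j,\nu_N).$$
\end{thmintro}

We now return to surfaces. Fix a polarization of $S$, a rank $r\geqslant1$, a line bundle $L$ and a second Chern class, and assume that every semistable Higgs sheaf with these invariants is stable. Let $N$ be the moduli space of stable pairs $(E,\phi:E\to E\otimes K_S)$ with $\det E\simeq L$ and $\operatorname{tr}\phi=0$. Let $\VW(t)$ be the refined invariant of Thomas \cite{Thomas}.

\begin{thmintro}[\S\ref{sec:higgs}]\label{thmD}
Let $S$ be any smooth projective surface.
\begin{enumerate}
\item The function $Z_N(y,t)$ is determined by the direct image of $\Phi_N$ to the Hitchin base $\bigoplus_{i=2}^rH^0(S,K_S^i)$. It satisfies
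$$Z_N(t,t)=\VW(t),\qquad Z_N(y,0)=\Sp_N(y),\qquad Z_N(1,t)=\vw.$$
\item With $w=r!$ we have
$$\VW=\vw-\frac1w\sum_{j}\Big(1-\frac1w\Big)^j\chi(N_j,\nu_N).$$
\end{enumerate}
\end{thmintro}

In rank two, part (b) reads $\VW=\vw-\sum_j2^{-j-1}\chi(N_j,\nu_N)$, where $N_j$ lies over an affine subspace of codimension $j+1$ in $H^0(S,K_S^2)$.

\medskip

Several special cases and ingredients were known. Theorem~\ref{thmA} is elementary if $N$ is smooth. For an isolated quasi-homogeneous singularity it is Steenbrink's formula for the spectrum \cite{Steenbrink}. The index is compared with motivic invariants in \cite{NO}, following Maulik, and with cohomological invariants by Descombes \cite{Descombes}. These comparisons localize with respect to a subtorus of $\ker\kappa$, and no such subtorus is available for a general surface. To our knowledge, the statements above are new in this generality.

The filtration of the Koszul complex used in \S\ref{sec:filtrations} is Saito's microlocal $V$-filtration \cite{Saito94}. It goes back to \cite{SS} for isolated singularities, and related arguments appear in Sabbah's proof of the Barannikov--Kontsevich theorem \cite{Sabbah}. The sum $\sum_ay^a[\DR_a]$ is an equivariant form of the spectral class of Maxim, Saito and Sch\"urmann \cite{MSS}. The idea of gluing $\cO_N^\vir$ from homology sheaves is due to Kiem and Savvas \cite{KiemSavvas}. We add two points. First, the eigenvalue of the monodromy measures the gap between two equivariant structures on the vanishing cycles, which produces the factor $\kappa^a$. Second, although $s$ provides no gluing of the local Koszul complexes, a bigraded version of their cohomology does glue, and it computes both sides of Theorem~\ref{thmA}.

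Our results are comparison theorems. We do not prove modularity, we do not treat strictly semistable sheaves, and we do not settle the conjectures of \cite[\S9]{MMSV}. We obtain a vector space whose character is $\VW(t)$, but the action of a $W$-algebra on it is only conjectured here.

\medskip

The plan is the following. In \S\ref{sec:dcrit} we choose charts and describe $\cO^\vir_N$ in them. Torus actions on Hodge modules are studied in \S\ref{sec:hodge}. Theorem~\ref{thmA} is proved in \S\ref{sec:koszul}, and Theorems~A$'$, \ref{thmB} and \ref{thmC} in \S\ref{sec:index}. We apply them to Higgs sheaves in \S\ref{sec:higgs}, and we discuss Hecke operators in \S\ref{sec:conj}.

\subsection{Notations}\label{sec:notations}
All schemes are of finite type over $\C$.

\smallskip\noindent
\textit{Tori.} A $T$-scheme is a scheme with an action of the torus $T$ which has an equivariant closed embedding in a smooth quasi-projective variety. By Sumihiro's theorem it is covered by invariant affine open subsets. A function has weight $\lambda$ if it spans a copy of the character $\lambda$. We replace $T$ by a finite cover whenever we need roots of finitely many characters, and all identities are understood for such a cover.

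\smallskip\noindent
\textit{Coherent sheaves.} By d\'evissage we have $G^T(N)=G^T(N^\red)$, so equivariant line bundles on $N^\red$ act on this group. We write $\chi_T$ for the alternating sum of the characters of the cohomology groups. Under \eqref{E:contracting} it is the expansion at $t=0$ of the rational function given by localization. The tangent and canonical sheaves of a smooth variety $U$ are $\Theta_U$ and $\omega_U$.

\smallskip\noindent
\textit{Hodge modules.} We use left $\cD$-modules, increasing Hodge filtrations and decreasing $V$-filtrations. A Hodge module on a singular scheme is viewed on a smooth ambient variety.

\section{D-critical schemes with a torus action}\label{sec:dcrit}

\subsection{Critical charts}
Let $(N,s)$ be a d-critical scheme \cite{Joyce}. A \emph{chart} $(R,U,W)$ consists of an open subscheme $R\subset N$, a smooth variety $U$, a function $W$ on $U$, and an identification of $R$ with the critical scheme of $W$, such that
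$$W|_{R^\red}=0,\qquad s|_R=W \bmod I^2.$$
Here $I\subset\cO_U$ is the ideal of $R$, generated by the partial derivatives of $W$. An \emph{equivalence} between two charts $(R,U,W)$ and $(R',U',W')$ is a pair of \'etale maps
$$U\xleftarrow{\ e\ }U''\xrightarrow{\ e'\ }U'$$
such that $We=W'e'$, and such that $e$ and $e'$ induce the same map from the critical scheme $R''$ of this function to $N$.

\begin{lemma}\label{L:equiv}
If $\dim U=\dim U'$, then every point $x\in R\cap R'$ lies in the image of $R''$ for some equivalence.
\end{lemma}

\begin{proof}
We use Moser's argument, working first with analytic germs at $x$. Two embeddings of a germ in smooth germs of equal dimension are isomorphic. We may thus assume that $U=U'$, that $W$ and $W'$ have the same Jacobian ideal $I$, and that $W'-W\in I^2$. Set $W_c=W+c(W'-W)$ for $c\in\C$. The partial derivatives of $W_c$ lie in $I$. They span $I/\mathfrak m_xI$ for $c=0$ and $c=1$, hence they generate $I$ for all $c$ outside a finite set which avoids $0$ and $1$. Near each such $c$ we can solve
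$$v_c(W_c)=W-W'$$
with a vector field $v_c\in I\Theta_U$ depending holomorphically on $c$. The flow of $v_c$ is the identity on the subscheme $R$, and it identifies the functions $W_c$ with each other. Following a path from $0$ to $1$, we get an isomorphism of germs $\rho:U\to U'$ with $W'\rho=W$ and $\rho|_R=\mathrm{id}$.

Embed $U'$ in an affine space and choose generators of $I$. Both conditions on $\rho$ become polynomial equations over $\cO_{U,x}$, whose unknowns are the coordinates of $\rho$ and the coefficients of these generators. By Artin approximation \cite{Artin} they have a solution on an \'etale neighborhood of $x$ which agrees with $\rho$ to first order. This solution is \'etale at $x$.
\end{proof}

\subsection{Oriented charts}\label{sec:oriented}
From now on $N$ is a $T$-scheme and $s$ has weight $\kappa$. A chart is \emph{equivariant} if $R$ is invariant, $T$ acts compatibly on $U$, and $W$ has weight $\kappa$. Such charts cover $N$ by \cite[\S2.6]{Joyce}.

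The virtual canonical bundle $K_{N,s}$ is a line bundle on $N^\red$. Each chart identifies it with $\omega_U^{\otimes2}|_{R^\red}$, compatibly with equivalences. If $u$ is a unit on $U$, then $(R,U\times\A^1,W+ux^2)$ is again a chart, and the identification is multiplied by $u\,dx^{\otimes2}$, see \cite[\S2.4]{Joyce}. We let $T$ act on $K_{N,s}$ so that
\begin{equation}\label{E:canonical}
K_{N,s}|_{R^\red}=\omega_U^{\otimes 2}\otimes\kappa^{-\dim U}|_{R^\red}
\end{equation}
in every equivariant chart. This is consistent. Indeed, adding a square does not change the action, and the translate by an element of $T$ of an equivalence between two equivariant charts is again an equivalence.

An \emph{orientation} is an equivariant square root $K_{N,s}^{1/2}$. An \emph{oriented chart} of dimension $2m$ is an equivariant chart with $\dim U=2m$, together with an equivariant isomorphism
$$o:\omega_U\otimes\kappa^{-m}|_{R^\red}\xrightarrow{\ \sim\ }K_{N,s}^{1/2}|_{R^\red}$$
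whose square is \eqref{E:canonical}.

\begin{lemma}\label{L:atlas}
For $m$ large enough, $N$ is covered by finitely many oriented charts of dimension $2m$ with $U$ affine.
\end{lemma}

\begin{proof}
Shrink an equivariant chart so that $U$ is affine and both $\omega_U$ and $K_{N,s}^{1/2}|_{R^\red}$ have homogeneous generators. The squares of these generators differ by a homogeneous unit on $R^\red$. After shrinking again, it lifts to a homogeneous unit $u$ on $U$. Adding $ux^2$ to $W$, where $x$ is given the weight which makes this term of weight $\kappa$, turns the discrepancy into a square. The new chart therefore admits an isomorphism $o$. Finally, we add squares to make all dimensions equal to $2m$.
\end{proof}

We fix such a cover. For an equivalence between two oriented charts, the pullbacks of $o$ and $o'$ have the same square. They therefore differ by a locally constant sign $\varepsilon$ on $R''$.

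\subsection{The virtual structure sheaf}\label{sec:virtual}
In a chart, the derivatives of $W$ embed the normal cone $C_{R/U}$ in the vector bundle $\Omega_U|_R$. The kernel of $\Omega_U|_R\to\Omega_R$ is the image of the Hessian, and $C_{R/U}$ is stable under translation by this image \cite[\S3]{BF}.

Let $E$ be a vector bundle, defined \'etale locally on $N$, with a surjection to $\Omega_N$. Let $C_E\subset E$ be the preimage of $C_{R/U}$ under a local lift $E\to\Omega_U|_R$. It does not depend on the lift. It does not depend on the chart either, by Lemma~\ref{L:equiv} and because adding a square multiplies both the cone and the bundle by a line. Viewing $N$ as the zero section of $E$, we set
$$\cT_i(E)=\mathcal{T}or_i^{\cO_E}(\cO_{C_E},\cO_N).$$
A linear map $\rho:E\to E'$ over $\Omega_N$ satisfies $\rho^{-1}(C_{E'})=C_E$, so it induces $\rho^*:\cT_i(E')\to\cT_i(E)$.

\begin{lemma}[cf.\ \cite{KiemSavvas}]\label{L:tor}
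The map $\rho^*$ is an isomorphism, and it is independent of $\rho$.
\end{lemma}

\begin{proof}
The question is local. If $\rho$ is surjective, then $C_E=C_{E'}\times\ker\rho$, and $\rho^*$ is invertible by the K\"unneth formula. Now let $\rho_0,\rho_1$ be arbitrary. Choose a vector bundle $P$ with a surjection $\iota$ to the kernel of $E'\to\Omega_N$. The projection $p:E\oplus P\to E$ and the map $p'=\rho_0+\iota:E\oplus P\to E'$ are surjections over $\Omega_N$. For $j=0,1$ we have $\rho_j=p'\sigma_j$ for some linear section $\sigma_j$ of $p$. Hence $\rho_j^*=(p^*)^{-1}p'^*$.
\end{proof}

Fix an equivariant closed embedding of $N$ in a smooth quasi-projective variety $A$, and let $E=\Omega_A|_N\otimes\kappa^{-1}$. Equivariant charts show that $C_E$ is invariant. We write $\cT_i=\cT_i(E)$ and
\begin{equation}\label{E:virtual}
\cO_N^\vir=\sum_i(-1)^i[\cT_i],\qquad \hO_N=\cO_N^\vir\otimes K_{N,s}^{1/2},\qquad [N]^\vir=0_E^![C_E].
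\end{equation}

\begin{remark}\label{R:usual}
Suppose that $N$ is the truncation of a $(-1)$-shifted symplectic derived scheme whose form has weight $\kappa$. Its obstruction sheaf is then $\Omega_N\otimes\kappa^{-1}$. By the Darboux theorem \cite{BBJ}, the cone of Behrend and Fantechi in any vector bundle surjecting onto this sheaf is the cone defined above. By Lemma~\ref{L:tor}, the classes \eqref{E:virtual} are the usual ones \cite{BF}, \cite{FG}, \cite{NO}.
\end{remark}

\section{Hodge modules with a torus action}\label{sec:hodge}

\subsection{Graded de Rham complexes}
Let $(M,F)$ be a $\cD$-module with a good filtration on a smooth variety $Y$ of dimension $n$. We consider the $\cO_Y$-linear complex
$$\gDR q(M)=\big[\gr^F_qM\to\Omega_Y^1\otimes\gr^F_{q+1}M\to\dots\to\Omega^n_Y\otimes\gr^F_{q+n}M\big]$$
in degrees $-n,\dots,0$. The sum of these complexes over $q$ is the Koszul complex of the finitely generated $\Sym\Theta_Y$-module $\omega_Y\otimes\gr^FM$, so its cohomology is coherent over $\cO_Y$. Thus $\gDR q(M)$ is acyclic for all but finitely many $q$.

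We will use the following results of Saito \cite[\S\S2.3, 3.2]{Saito88}, \cite[\S2]{Saito90}. They hold if $(M,F)$ underlies a mixed Hodge module, and they pass to the eigenspaces of an automorphism of finite order.
\begin{enumerate}[label=(H\arabic*),leftmargin=11mm]
\item The sheaf $\gr^FM$ is annihilated by the ideal of the reduced support of $M$. The cohomology sheaves of $\gDR q(M)$ do not depend on the ambient variety.
\item Morphisms of mixed Hodge modules are strict for $F$. If $h$ is projective on the support of $M$, then the direct image $h_+(M,F)$ is strict, and $Rh_*\gDR q(M)=\gDR q(h_+M)$.
\item Let $z$ be a local coordinate and let $V$ be the $V$-filtration along $z=0$, normalized so that $\partial_zz-\gamma$ is nilpotent on $\gr_V^\gamma$. The maps
$$z:F_pV^\gamma M\to F_pV^{\gamma+1}M,\qquad \partial_z:F_p\gr_V^{\gamma}M\to F_{p+1}\gr_V^{\gamma-1}M$$
are bijective for $\gamma>0$ and for $\gamma<1$ respectively. The second one is also bijective for $\gamma=1$ if $M$ is the extension by zero of its restriction to $z\neq0$.
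\end{enumerate}

\subsection{$T$-finite modules}
Let $Y$ be a smooth $T$-scheme. An element $\xi$ of the Lie algebra of $T$ defines a vector field $\xi_Y$, which multiplies a function of weight $\lambda$ by $\langle\lambda,\xi\rangle$. Recall that a $\cD_Y$-module $M$ is weakly equivariant if it is an equivariant $\cO_Y$-module and the action of $\cD_Y$ is equivariant. In this case $\xi$ also acts on $M$ by the derivative $\xi_{\rm eq}$ of the $T$-action. The difference $\theta_\xi=\xi_Y-\xi_{\rm eq}$ is an equivariant $\cD_Y$-linear endomorphism of $M$.

\begin{definition}
A filtered $\cD_Y$-module is \emph{$T$-finite} if, for some finite cover of $T$, it has a weakly equivariant structure which preserves $F$ and for which every $\theta_\xi$ is nilpotent.
\end{definition}

\begin{lemma}\label{L:finite}
Let $M$ be $T$-finite, and let $h:Y\to Y'$ be an equivariant map of smooth $T$-schemes.
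\begin{enumerate}
\item The structure in the definition is unique. Every $\cD_Y$-submodule of $M$ is invariant, and every $\cD_Y$-linear map between $T$-finite modules is equivariant.
\item For the induced weakly equivariant structure on $\cH^i(h_+M)$, every $\theta_\xi$ is nilpotent. In particular, $T$ acts trivially on the de Rham cohomology of $M$.
\item If $M$ underlies a mixed Hodge module and $h$ is projective on its support, then $\cH^i(h_+M)$ is $T$-finite, and in $G^T(Y')$ we have
$$h_*[\gDR q(M)]=\sum_i(-1)^i[\gDR q(\cH^i(h_+M))].$$
\end{enumerate}
\end{lemma}

\begin{proof}
On sections over an invariant affine open set, $\xi_Y=\xi_{\rm eq}+\theta_\xi$ is the Jordan decomposition of $\xi_Y$. The weight spaces are thus the generalized eigenspaces of the operators $\xi_Y\in\cD_Y$, which proves (a).

For (b), we check that the endomorphism $\theta_\xi$ of $\cH^i(h_+M)$ is induced by that of $M$. If $h$ is a closed embedding, then $h_+M$ is generated by its submodule annihilated by the ideal of $Y$, which is $M\otimes\omega_Y\otimes\omega_{Y'}^{-1}$, and the two endomorphisms agree there. If $h$ is a projection $P\times Y'\to Y'$, then $h_+M$ is computed by the relative de Rham complex $\Omega_P^\bullet\otimes M$. On this complex Cartan's formula gives
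$$\xi_{\rm eq}=[d,\iota_{\xi_P}]+\xi_{Y'}-\theta_\xi,$$
and the first term acts by zero on cohomology. The general case follows by factoring $h$ through its graph.

The filtered complex $h_+M$ is equivariant, as is the isomorphism in (H2). So (c) follows from (b) and strictness.
\end{proof}

We call the structure in (a) the \emph{canonical} one. For a closed embedding $h$, the description above shows that a Hodge module $M$ is $T$-finite if and only if $h_+M$ is. Moreover, two smooth affine $T$-schemes which contain the same affine $T$-scheme as a closed subscheme embed compatibly in a common representation. So $T$-finiteness makes sense for a Hodge module on a singular $T$-scheme. By uniqueness it may be checked on an invariant open cover, and it makes the cohomology sheaves of $\gDR q(M)$ canonically equivariant.

\subsection{Contracting actions}
The next result is a $K$-theoretic form of the description of stalks of monodromic Hodge modules, see \cite{ChenDirks}.

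\begin{proposition}\label{P:contract}
Let $T=\Gm$ act on $B=\A^d$ as in \eqref{E:contracting}, and let $M$ be a $T$-finite mixed Hodge module on $B$. Then $\chi_T(B,\gDR q(M))$ involves only nonnegative powers of $t$, and its constant term is $\sum_i(-1)^i\dim\gr_q^FH^i(B,M)$. The same holds for each eigenspace of an automorphism of $M$ of finite order.
\end{proposition}

\begin{proof}
We push forward by the finite map $(x_i)\mapsto(x_i^{w/w_i})$. By Lemma~\ref{L:finite}, we may thus assume that all coordinates have weight $t^w$. The statement is clear for modules supported at the origin, since they are direct images from a point.

Let $b:\widetilde B\to B$ be the blow-up of the origin, which is a line bundle over $\PP^{d-1}$. Let $\widetilde M$ be the extension by zero to $\widetilde B$ of $M|_{B\setminus0}$. It is monodromic, hence $T$-finite, because the Hodge filtration of a monodromic Hodge module is graded \cite{TSaito}. The cone of $b_*\widetilde M\to M$ is supported at the origin. The associated long exact sequence is strict, and it is equivariant by Lemma~\ref{L:finite}(a). So it is enough to show that the hypercohomology of every $\gDR q(\widetilde M)$ has only positive weights. Indeed, the de Rham cohomology of $\widetilde M$ then has only positive weights, so it vanishes by Lemma~\ref{L:finite}(b).

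This can be checked over an affine open subset $P\subset\PP^{d-1}$ on which $\widetilde B=P\times\A^1$, with fiber coordinate $z$. Let $\widetilde M^\gamma$ be the generalized eigenspace of $\partial_zz$ with eigenvalue $\gamma$. It has weight $t^{w(\gamma-1)}$, and it is identified with $\gr_V^\gamma\widetilde M$ as a filtered module. We filter $\gDR q(\widetilde M)$ by the degree of the forms along $P$. In weight $t^{w\gamma}$, the graded pieces are the complexes
$$\Omega_P^i\otimes\big[\gr^F_p\widetilde M^{\gamma+1}\xrightarrow{\ \partial_z\ }\gr^F_{p+1}\widetilde M^{\gamma}\,dz\big].$$
By (H3) they are acyclic for all $\gamma\leqslant0$. Every step is compatible with automorphisms of $M$.
\end{proof}

\section{Vanishing cycles and Koszul complexes}\label{sec:koszul}

\subsection{The graph module}
Let $(R,U,W)$ be an oriented chart of dimension $2m$. Let $z$ be the coordinate of $\A^1$ and write $\partial=\partial_z$. The direct image of $\cO_U$ by the graph $U\to U\times\A^1$ of $W$ is
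$$\cB=\bigoplus_{j\geqslant0}\cO_U\,\partial^j\delta,\qquad F_p\cB=\bigoplus_{j\leqslant p}\cO_U\,\partial^j\delta.$$
For $g\in\cO_U$ and $v\in\Theta_U$ we have
\begin{equation}\label{E:graph}
v\cdot g\partial^j\delta=v(g)\,\partial^j\delta-v(W)g\,\partial^{j+1}\delta,\qquad
z\cdot g\partial^j\delta=Wg\,\partial^j\delta-jg\,\partial^{j-1}\delta.
\end{equation}
Up to a shift, $F$ is the Hodge filtration, so (H3) applies to $\cB$. The filtered $\cD_U$-module underlying the Tate twisted vanishing cycles $\varphi_W(\Q_U[2m])(m)$ is
\begin{equation}\label{E:phi}
\Phi=\bigoplus_{-1<\beta\leqslant0}\Phi_\beta,\qquad \Phi_\beta=\gr_V^\beta\cB,\qquad F_p\Phi_\beta=F_{p-m}\gr_V^\beta\cB.
\end{equation}

We let $T$ act on $\cB$ by giving $\partial^j\delta$ the weight $\kappa^{-j}$, and we call this the \emph{natural} structure. It preserves $F$. It also preserves $V$, by uniqueness of the $V$-filtration.

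\begin{lemma}\label{L:twist}
The filtered $\cD_U$-module $\gr_V^\gamma\cB$ is $T$-finite. Its natural structure is its canonical structure tensored by $\kappa^\gamma$.
\end{lemma}

\begin{proof}
Let $g$ have weight $\lambda$ and set $b=g\partial^j\delta$. By \eqref{E:graph} we have $\partial z\cdot b=Wg\,\partial^{j+1}\delta-jb$. Since $\xi_U(W)=\langle\kappa,\xi\rangle W$, we deduce that
$$\xi_U\cdot b=\langle\lambda\kappa^{-j},\xi\rangle\, b-\langle\kappa,\xi\rangle\,\partial z\cdot b.$$
So $\theta_\xi=-\langle\kappa,\xi\rangle\partial z$ for the natural structure. After tensoring by $\kappa^{-\gamma}$ it becomes $-\langle\kappa,\xi\rangle(\partial z-\gamma)$, which is nilpotent on $\gr_V^\gamma\cB$.
\end{proof}

\subsection{The Donaldson--Thomas Hodge module}\label{sec:DT}
Vanishing cycles commute with \'etale pullback. Hence an equivalence between two oriented charts identifies the pullbacks to $R''$ of the two modules \eqref{E:phi}. By \cite[Thm.~3.1]{BBDJS}, if two \'etale maps are compatible with the functions and agree on the critical scheme, then their relative Jacobian on the reduced critical scheme is a sign, and the induced isomorphisms of vanishing cycles differ by this sign. So the identification, once multiplied by the sign $\varepsilon$ of \S\ref{sec:oriented}, does not depend on the equivalence. These maps glue the modules \eqref{E:phi} to the mixed Hodge module $\Phi_N$ of \cite[Thm.~6.9]{BBDJS}.

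The gluing respects the decomposition by $\beta$. By Lemma~\ref{L:twist}, each $\Phi_{N,\beta}$ is $T$-finite. The complexes
$$\DR_{q+\beta}\Phi_N=\gDR q(\Phi_{N,\beta})$$
will always carry the canonical structure. By (H1), their cohomology sheaves are equivariant coherent sheaves on $N^\red$.

\subsection{Two filtrations of the Koszul complex}\label{sec:filtrations}
In an oriented chart, contraction with $dW$ defines the equivariant complex
$$\Kos=\big[\textstyle\bigwedge^{2m}(\Theta_U\otimes\kappa)\to\dots\to\Theta_U\otimes\kappa\to\cO_U\big]$$
in degrees $-2m,\dots,0$. We set $\widehat\Kos=\Kos\otimes\omega_U\otimes\kappa^{-m}$. We view $\cB$ as a filtered $\cD_U$-module. By \eqref{E:graph}, for $p\geqslant0$ the complex $\gDR p(\cB)$ has terms $\Omega_U^i\,\partial^{p+i}\delta$ and differential $-dW\wedge$. Hence there is an equivariant isomorphism
\begin{equation}\label{E:KosB}
\widehat\Kos\simeq\kappa^{p+m}\otimes\gDR p(\cB),
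\end{equation}
where $\cB$ has its natural structure. Through \eqref{E:KosB}, the subcomplexes $\gDR p(V^\gamma\cB)$ define a filtration $V$ of $\widehat\Kos$ by complexes of equivariant coherent sheaves. It has finitely many steps with $\gamma\leqslant0$, because $V$ is discrete and exhaustive.

\begin{proposition}\label{P:V}
The following hold for $p$ large enough.
\begin{enumerate}
\item The complex $V^{>0}\widehat\Kos$ is acyclic, and so is $\DR_a\Phi$ for $a>p+m$.
\item For $\gamma\leqslant0$ and $a=p+m+\gamma$, there is an equivariant isomorphism
$$\gr_V^\gamma\widehat\Kos\simeq\kappa^a\otimes\DR_a\Phi.$$
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{E:graph}, the element $z$ acts on $\gr^F\cB$ as multiplication by $W$. So (H3) gives a short exact sequence of complexes
$$0\to\gDR p(V^{>0}\cB)\xrightarrow{\ W\ }\gDR p(V^{>0}\cB)\to\gDR p(V^{>0}\cB/V^{>1}\cB)\to0.$$
The last complex is a finite extension of the complexes $\gDR p(\gr_V^\gamma\cB)$ with $0<\gamma\leqslant1$. The filtration $F$ is good on each $\gr_V^\gamma\cB$, so these are acyclic for $p\gg0$. Thus $W$ acts bijectively on the cohomology sheaves of $\gDR p(V^{>0}\cB)$. These sheaves are coherent, so by Nakayama's lemma they vanish along $W=0$. On the open set $W\neq0$ we have $V^{>0}\cB=\cB$, and $\Kos$ is exact there because $W$ vanishes on $R^\red$. This proves the first claim of (a). The second one holds because $F$ is good on $\Phi$.

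For (b), write $\gamma=\beta-j$ with $-1<\beta\leqslant0$ and $j\geqslant0$. By (H3), the $\cD_U$-linear map $\partial^j$ identifies $F_{l-j}\gr_V^\beta\cB$ with $F_l\gr_V^\gamma\cB$ for all $l$. By Lemma~\ref{L:finite}(a) it is equivariant for the canonical structures. For these structures, \eqref{E:phi} therefore gives
$$\gDR p(\gr_V^\gamma\cB)\simeq\gDR{p-j+m}(\Phi_\beta)=\DR_a\Phi.$$
Passing to the natural structure contributes $\kappa^\gamma$ by Lemma~\ref{L:twist}, and \eqref{E:KosB} contributes $\kappa^{p+m}$.
\end{proof}

The second filtration is the $I$-adic one. Let $J^k\Kos$ be the subcomplex whose term in degree $-i$ is $I^{k-i}\bigwedge^i(\Theta_U\otimes\kappa)$, where $I^l=\cO_U$ for $l\leqslant0$.

\begin{proposition}\label{P:J}
The complex $J^k\Kos$ is acyclic for $k\gg0$. There are equivariant isomorphisms $\cH^{-i}(\gr_J\Kos)\simeq\cT_i|_R$, which are compatible with equivalences of charts.
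\end{proposition}

\begin{proof}
The Rees algebra $\bigoplus_{l\geqslant0}I^l$ is a quotient of $\Sym(\Theta_U\otimes\kappa)$. Its Koszul homology is coherent over $\cO_U$, so it vanishes in large degrees. For $k\geqslant2m$, the degree $k$ part of its Koszul complex is $J^k\Kos$. This proves the first claim. Next, $\gr_J\Kos$ is the Koszul complex of $\bigoplus_lI^l/I^{l+1}=\cO_{C_{R/U}}$. It therefore computes $\cT_i(\Omega_U|_R\otimes\kappa^{-1})$. As $R$ is affine, there is an equivariant map $\Omega_A|_R\to\Omega_U|_R$ over $\Omega_R$. The second claim now follows from Lemma~\ref{L:tor}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}\label{sec:proofA}
Choose $p$ and $k$ large enough for all the charts of our finite cover. We stop the filtrations $V$ and $J$ at the acyclic steps $V^{>0}$ and $J^k$. The complexes $\Kos$ and $\widehat\Kos$ differ by a line bundle, so both carry both filtrations. In each chart, Propositions~\ref{P:V} and \ref{P:J} give two finite spectral sequences of equivariant coherent sheaves. Indexed by total degree, they read
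\begin{align*}
{}^V\!E_1^i&=\bigoplus_a\kappa^a\otimes\cH^i(\DR_a\Phi_N)|_R, & {}^V\!E_\infty^i&=\gr_V\cH^i(\widehat\Kos),\\
{}^J\!E_1^i&=\cT_{-i}|_R, & {}^J\!E_\infty^i&=\gr_J\cH^i(\Kos).
\end{align*}
The filtration $J$ of $\cH^i(\widehat\Kos)$ induces one on ${}^V\!E_\infty^i$, and $V$ induces one on ${}^J\!E_\infty^i$. The Zassenhaus lemma gives an equivariant isomorphism
$$\gr_J{}^V\!E_\infty^i\simeq\gr_V{}^J\!E^i_\infty\otimes\omega_U\otimes\kappa^{-m}.$$
The left hand side is a sheaf on $R^\red$ by (H1), hence so is the right hand side. We may thus apply $o$, and we get
\begin{equation}\label{E:zassenhaus}
\gr_J{}^V\!E_\infty^i\simeq\gr_V{}^J\!E^i_\infty\otimes K_{N,s}^{1/2}.
\end{equation}

We claim that all these data glue. The first pages are restrictions of global equivariant sheaves. Whether two subsheaves, or two morphisms, agree on the overlap of two charts can be checked \'etale locally, and without regard to $T$. By Lemma~\ref{L:equiv} we may therefore pull back along an equivalence. The Koszul complex, its two filtrations and the isomorphisms of Proposition~\ref{P:V}(b) commute with \'etale pullback. So the equivalence identifies the spectral sequences of the two charts, the filtrations on their last pages, and their Zassenhaus isomorphisms.

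On ${}^J\!E_1$, this identification is the transition map of the global sheaf, by Proposition~\ref{P:J}. On ${}^V\!E_1$, it is $\varepsilon$ times the transition map, by \S\ref{sec:DT}. A locally constant sign preserves subsheaves and commutes with differentials. By induction on the page, the differentials glue, and so do all pages and the filtrations on the last ones. Finally, the two isomorphisms $o$ differ by the same sign $\varepsilon$. The signs cancel, so the isomorphisms \eqref{E:zassenhaus} glue as well. All the glued subsheaves and maps are equivariant, because they are so on each invariant open set $R$.

The alternating sum of the classes of a page does not depend on the page. Hence in $G^T(N)$ we have
\begin{align*}
\sum_a\kappa^a[\DR_a\Phi_N]&=\sum_i(-1)^i[\gr_J{}^V\!E^i_\infty]\\
&=\sum_i(-1)^i[\gr_V{}^J\!E_\infty^i]\otimes K_{N,s}^{1/2}=\cO_N^\vir\otimes K_{N,s}^{1/2}.
\end{align*}
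Theorem~\ref{thmA} is proved.\qed

\section{The two-variable index}\label{sec:index}

\subsection{Direct images}\label{sec:proofB}
The definition of $\DR_a$ applies to any $T$-finite mixed Hodge module with an automorphism of finite order, whose eigenvalues we label by $-1<\beta\leqslant0$ as for the monodromy.

\begin{proof}[Proof of Theorem~A$\,'$ and of its corollary]
Embed $N$ in $A\times B$ by the graph of $h$. The formula follows from Theorem~\ref{thmA} and from Lemma~\ref{L:finite}(c), applied to the projection to $B$ and to each eigenspace. By (H2) and Lemma~\ref{L:finite}(a), the simple constituents of a $T$-finite Hodge module are $T$-finite, and $[\DR_a]$ is the sum of their contributions. By uniqueness of the canonical structure, each contribution depends only on the isomorphism class of the constituent. This proves the second claim. If $B$ is a point, then $T$ acts trivially on $H^i(N,\Phi_N)$ by Lemma~\ref{L:finite}(b), and the formula becomes $\chi_T(N,\hO_N)=\Sp_N(\kappa)$.
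\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Part (b) is obtained by applying $\chi_T$ to Theorem~\ref{thmA}. By Lemma~\ref{L:finite}(c) we have
$$Z_N(y,t)=\sum_{i,a}(-1)^iy^a\,\chi_T\big(B,\DR_a\cH^i(h_*\Phi_N)\big).$$
As above, this depends only on the class of $h_*\Phi_N$. The character of an equivariant coherent sheaf on $B$ is a Laurent polynomial in a root of $t$, divided by $\prod_i(1-t^{w_i})$. By Proposition~\ref{P:contract}, no negative power of $t$ occurs in $Z_N$. By the same proposition and the Leray spectral sequence of $h$, the constant term is $\Sp_N(y)$.

It remains to set $y=1$. For each weight, the finitely many non-acyclic complexes $\DR_a\Phi_N$ give a spectral sequence of finite-dimensional spaces, which converges to the part of that weight in the de Rham cohomology of $\Phi_N$. By Lemma~\ref{L:finite}(b), only the trivial weight contributes. Hence $Z_N(1,t)=\chi(N,\Phi_N)$. This is $\chi(N,\nu_N)$, because $\nu_N$ is the pointwise Euler characteristic of $\Phi_N$, see \cite[\S1.2]{Behrend}.
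\end{proof}

\begin{example}
Let $N=\A^1$, with a coordinate of weight $t^2$, and let $\kappa=t$. Then
$$Z_N(y,t)=\frac{y^{-1/2}t^2-y^{1/2}}{1-t^2},\qquad Z_N(y,0)=-y^{1/2},\qquad Z_N(t,t)=\frac{-1}{t^{1/2}+t^{-1/2}}.$$
The Behrend count is $-1$ and the virtual count is $-1/2$. They are the limits of $Z_N$ at $(1,1)$ along the lines $y=1$ and $y=t$.
\end{example}

\begin{example}\label{ex:x2y}
Let $W=x_1^2x_2$ on $\A^2$, where $x_i$ has weight $t_i$, so that $\kappa=t_1^2t_2$. The scheme $N$ is a line with an embedded point. The module $\Phi_N$ is the sum of a skyscraper at the origin and of the rank one module generated by $x_2^{1/2}$ on the line. This gives
$$\sum_ay^a\chi_T(N,\DR_a\Phi_N)=1+\frac{t_2^{1/2}(y^{-1/2}-y^{1/2})}{1-t_2}.$$
At $y=\kappa$ we find $(1+t_1)(1-t_1t_2)/t_1(1-t_2)$, which is indeed the character of $\widehat\Kos$.
\end{example}

\subsection{Weighted Euler characteristics}\label{sec:proofC}
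We now prove Theorem~\ref{thmC}, so $T=\Gm$ and $\kappa=t^k$. The argument combines Behrend's description of the cone $C_E$ with the Lagrangian description of equivariant Chern--Schwartz--MacPherson classes, see \cite{AMSS}. The use of general linear sections is as in the theory of Milnor classes \cite{PP}.

For an invariant constructible function $f$ on a $T$-scheme $Y$, let $c_*^T(f)$ be Ohmoto's equivariant Chern class \cite{Ohmoto}. The transformation $c_*^T$ commutes with proper direct images. It sends the Euler obstruction $\mathrm{Eu}_Z$ of an invariant subvariety $Z$ to the direct image of $c^T(\widehat\Theta_Z)\cap[\widehat Z]$, where $\widehat Z$ is the Nash blow-up and $\widehat\Theta_Z$ is its tautological bundle. Set $u=c_1(t)$. If $Y^T$ is proper, localization defines $\int_Yc_*^T(f)\in\Q[u^{\pm1}]$. We put
$$\ell_Y(f)=\int_Yc_*^T(f)\,\Big|_{u=1/k}.$$

\begin{lemma}\label{L:behrend}
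We have $\int_{[N]^\vir}1=\ell_N(\nu_N)$.
\end{lemma}

\begin{proof}
By \cite[\S4]{Behrend}, the cycle $[C_E]$ is conic Lagrangian in $T^*A$. Writing it as $\sum_Zn_Z[T_Z^*A]$, we have $\nu_N=\sum_Z(-1)^{\dim Z}n_Z\,\mathrm{Eu}_Z$. The subvarieties $Z$ are invariant because $T$ is connected. The conormal variety $T_Z^*A$ is the proper birational image of the vector bundle $\ker(\Omega_A\to\widehat\Theta_Z^\vee)$ on $\widehat Z$. Hence its contribution to $0^!_E[C_E]$ is the direct image of
$$e^T(\widehat\Theta_Z^\vee\otimes\kappa^{-1})=(-1)^{\dim Z}\sum_ic_i^T(\widehat\Theta_Z)\,(ku)^{\dim Z-i}.$$
The integral of this class has degree zero in $u$, so we may set $ku=1$. The result is $(-1)^{\dim Z}\ell_N(\mathrm{Eu}_Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Composing $h$ with the finite map $(x_i)\mapsto(x_i^{w/w_i})$, we may assume that all coordinates of $B$ have weight $t^w$, and that $g_1,\dots,g_d$ are general linear coordinates. Set $B_j=\{g_1=\dots=g_j=0,\ g_{j+1}=1\}$. By Lemma~\ref{L:behrend}, the virtual count is $\ell_B(f)$ with $f=h_*\nu_N$. We have $\chi(B_j,f)=\chi(N_j,\nu_N)$. We also have $f(0)=\chi(N,\nu_N)$, since $0$ is the only fixed point of $B$. It is therefore enough to prove that
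\begin{equation}\label{E:conic}
\ell_B(f)=f(0)-\frac kw\sum_j\Big(1-\frac kw\Big)^j\chi(B_j,f)
\end{equation}
for any invariant constructible function $f$, when the coordinates are general with respect to $f$.

This is clear if $f$ is supported at the origin. By resolution of singularities and induction on the support, we may thus assume that $f=\pi_*1_Y$. Here $P$ is a smooth projective variety with a map to $\PP^{d-1}$, the variety $Y$ is the total space of the pullback of $\cO(-1)$ to $P$, and $\pi:Y\to B$ is the obvious map. Let $H$ be the hyperplane class on $P$. The fixed locus of $Y$ is $P$, and its normal bundle has first Chern class $-H-wu$. Hence
$$\ell_B(f)=\int_Pc(\Theta_P)\,\frac{1-H-w/k}{-H-w/k}=\chi(P)-\int_P\frac{c(\Theta_P)}{H+w/k}.$$
We have $f(0)=\chi(P)$. By Bertini's theorem the loci $P_j=\{g_1=\dots=g_j=0\}$ in $P$ are smooth of codimension $j$, or empty. Since $\pi^{-1}(B_j)\simeq P_j\setminus P_{j+1}$, adjunction gives
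$$\chi(B_j,f)=\int_Pc(\Theta_P)\,\frac{H^j}{(1+H)^{j+1}}.$$
Now \eqref{E:conic} follows from $H^d=0$ and from the identity
\[
\frac kw\sum_{j\geqslant0}\Big(1-\frac kw\Big)^j\frac{H^j}{(1+H)^{j+1}}=\frac1{H+w/k}.\qedhere
\]
\end{proof}

\begin{example}
In Example~\ref{ex:x2y}, take $t_1=t^a$ and $t_2=t^b$ with $a,b>0$. The Behrend function is $1$ at the origin and $-1$ elsewhere. Theorem~\ref{thmC} gives the virtual count $1+(2a+b)/b$, which is the value at $t=1$ of the character found there.
\end{example}

\section{Higgs sheaves on surfaces}\label{sec:higgs}

\subsection{The moduli space}
Let $S$ and $N$ be as in Theorem~\ref{thmD}. The torus $T=\Gm$ scales the Higgs field, with the convention that linear functions of $\phi$ have weight $t$. The scheme $N$ is quasi-projective, the action is linearized, and the Hitchin map
$$h:N\to B=\bigoplus_{i=2}^rH^0(S,K_S^i)$$
is projective, see \cite[\S6]{Simpson} and \cite{TT}. The coordinates of the $i$-th summand have weight $t^i$, so \eqref{E:contracting} holds.

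\begin{proposition}\label{P:higgs}
The $T$-scheme $N$ has an oriented d-critical structure of weight $t$, for which
$$\chi_T(N,\hO_N)=\VW(t),\qquad \int_{[N]^\vir}1=\VW.$$
\end{proposition}

\begin{proof}
Let $\mathfrak M$ be the derived stack of torsion-free sheaves $E$ of rank $r$ with an isomorphism $\det E\simeq L$. It is quasi-smooth, and its tangent complex is the trace-free part $\RHom(E,E)_0[1]$. The stack $T^*[-1]\mathfrak M$ has a $(-1)$-shifted symplectic form \cite{Calaque}, which has weight $t$ for the scaling of the fibers. By Serre duality, its truncation is the stack of pairs $(E,\phi)$ with $\operatorname{tr}\phi=0$. The open substack of stable pairs is a $\mu_r$-gerbe over $N$. The d-critical structure of \cite{BBBJ} and the obstruction theory descend to $N$. The assertion on cones in Remark~\ref{R:usual} is \'etale local, so it applies here.

The virtual tangent bundle has class
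\begin{equation}\label{E:tangent}
\RHom(E,E\otimes K_S)_0\otimes t^{-1}-\RHom(E,E)_0.
\end{equation}
By Serre duality again, the determinant of its dual has the equivariant square root
$$\det\RHom(E,E)_0\otimes t^{-\operatorname{vdim}\mathfrak M/2}.$$
On $N^\red$ this determinant is isomorphic to $K_{N,s}$ by \cite{BBJ}. The isomorphism is equivariant. Indeed, two linearizations of a line bundle on a reduced connected scheme differ by a character. Each connected component of $N$ contains a fixed point $x$, at which both fibers have the character $\det(T_x^*N)^{2}\,t^{-\dim T_xN}$. We thus obtain an orientation.

The class \eqref{E:tangent} is also that of the obstruction theory used in \cite{TT} and \cite{Thomas}. The virtual class and the virtual structure sheaf of the projective scheme $N^T$ depend only on its scheme structure and on the class of its virtual tangent bundle \cite{Siebert}, \cite{ThomasFulton}. Two equivariant square roots of a line bundle on $N^T$ have the same rational equivariant Chern character. So the virtual localization formulas for our invariants are the definitions of $\VW(t)$ and $\VW$. Since $\VW(t)=\VW(t^{-1})$ by \cite{Thomas}, our convention for $t$ plays no role.
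\end{proof}

\subsection{Proof of Theorem~\ref{thmD}}
By Proposition~\ref{P:higgs}, part (a) is Theorem~\ref{thmB} with $\kappa=t$, and part (b) is Theorem~\ref{thmC} with $k=1$.\qed

\begin{remark}\leavevmode
\begin{enumerate}
\item If $g_1,\dots,g_d$ are very general, then Theorem~\ref{thmD}(b) holds for all values of $c_2$ at once. Thus $\VW$ is the Euler integral of $h_*\nu_N$ against a single constructible function on the Hitchin base, which is independent of $c_2$.
\item If $N$ is proper, then $\VW(t)=\Sp_N(t)$. This holds for any $K_S$, and whether or not $N$ is smooth.
\item The corollary to Theorem~A$'$ also applies to stable pairs on the canonical bundle of a del Pezzo surface. Their moduli spaces are projective, and they are open in $(-1)$-shifted cotangent stacks \cite{Toda}. So their Nekrasov--Okounkov index is computed by the critical cohomology studied by Zhao \cite{Zhao}, even if the surface is not toric.
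\end{enumerate}
\end{remark}

\section{A conjecture}\label{sec:conj}

Assume that $r$ is prime to the degree of $L$, so that stability is preserved by modifications at points. Write $N(n)$ for the moduli space with $c_2=n$, and set
$$\mathbf V=\bigoplus_{n,\,a,\,i}H^i\big(N(n),\DR_a\Phi_{N(n)}\big).$$
This space is graded by $n$, $a$, $i$ and the weight of $T$, and its graded pieces are finite-dimensional. By Theorem~\ref{thmD}, its supercharacter specializes to the refined Vafa--Witten series. By (H2), it is obtained by applying a functor to the complex $\bigoplus_nh_*\Phi_{N(n)}$ on the Hitchin base.

A modification at a point does not change the characteristic polynomial of a Higgs field, so Hecke correspondences live over the Hitchin base. For one-dimensional sheaves on symplectic surfaces, Davison, Hennecart, Kinjo, Schiffmann and Vasserot \cite{DHKSV} have constructed Hecke operators on the analogous complex of Hodge modules over the Chow variety. We expect the same picture here.

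\begin{conjecture}
The length one Hecke correspondences for sheaves on the total space $X$ of $K_S$ act on $\bigoplus_nh_*\Phi_{N(n)}$ by morphisms of complexes of mixed Hodge modules, up to shifts and Tate twists. The induced operators on $\mathbf V$ generate an action of a double of the algebra $W^+(X)$ of \cite[\S9.2]{MMSV}.
\end{conjecture}

This would exhibit the refined Vafa--Witten series of every surface as a character of an algebra of Hecke operators, as in Nakajima's theorem.

\end{document}
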